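\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Assumption}[Definition]{Assumption}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\title{Jump processes on the boundaries of groups and unimodular random graphs:\\
Poisson boundary, heat kernel and Weyl law}
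\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Kigami \cite{K} and Tokushige \cite{T} analysed the jump process that a random walk on a tree
induces on the Martin boundary. We study this process on Cayley graphs and unimodular random graphs,
with no geometric hypothesis other than the existence of a non-constant harmonic function of finite
energy. We prove that such functions generate the whole Poisson boundary, that the heat kernel is
$t^{-1+o(1)}$ at almost every point of the diagonal, and that the eigenvalues obey a Weyl law,
averaged over one period in the arithmetic case. The Weyl constant is twice the first
$\ell^2$-Betti number divided by the entropy of the walk.
\end{abstract}

\section{Introduction}
\footnote[0]{2020 {\it Mathematics Subject Classification}. 60J50, 31C20, 35P20, 20F65.}
\footnote[0]{{\it Key words and phrases}. Poisson boundary, Dirichlet form, Weyl law,
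$\ell^2$-Betti number, entropy, unimodular random graph.}
Let $G=(V,C)$ be an electric network with a root $o$, and suppose that its random walk
$\{Z_n\}_{n\geq0}$ is transient. The walk converges to a point of the Martin boundary $M$.
We write $\nu_x$ for the law of this point when $Z_0=x$, and $\nu=\nu_o$.
The measure space $(M,\nu)$ is the Poisson boundary. A function $f$ on $M$ has the harmonic extension
$Hf(x)=\int f\,d\nu_x$, and the energy $\cE$ of the network gives a quadratic form on the boundary:
\begin{align*}
\cF_M&:=\{f\in L^2(M,\nu):\cE(Hf,Hf)<\infty\},\\
\cE_M(f,f')&:=\cE(Hf,Hf').
\end{align*}
This form describes the jumps made by the walk when it is reflected at infinity and observed only
there. Its generator is the Dirichlet-to-Neumann operator at infinity. The construction goes back to
Silverstein \cite{S}; see also \cite{KLSS}.

The classical model is the unit disc, where $\cE_M$ is the Douglas integral and $\nu$ is the
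normalized arc length. The nonzero eigenvalues are $2\pi k$, $k\geq1$, each of multiplicity two.
So about $s/\pi$ eigenvalues lie below $s$, and the heat kernel on the diagonal is asymptotic to
$1/(\pi t)$ as $t\to0$.

On a tree, Kigami \cite{K} diagonalized $\cE_M$ explicitly and derived heat kernel estimates under
volume doubling. Tokushige \cite{T} combined Kigami's formula with the ergodic theory of \cite{LPP}
to treat biased walks on Galton-Watson trees, where doubling fails. For the simple random walk, his
on-diagonal exponent is $1$, as for the disc. Mathieu and Tokushige \cite{MT} constructed the process
for hyperbolic groups of conformal dimension less than $2$. For general networks, Nicolussi and
Pu\dj a \cite{NP} recently gave estimates for the first eigenvalue.

In this paper, we ask how much of the picture on the disc survives when nothing is known about the
shape of the graph or of its boundary. We have then no explicit eigenfunctions and no useful metric
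on $M$. It is not even clear that $\cF_M$ is dense in $L^2(M,\nu)$, that is, that the process lives
on the Poisson boundary and not on a proper quotient of it.

Our framework is that of unimodular random networks, which is recalled in Section 2.3.
Let $Q$ be the orthogonal projection, in $\ell^2$ of the edges, onto the gradients of harmonic
functions of finite energy. The {\it first $\ell^2$-Betti number} and the {\it entropy} are
\begin{equation}\label{bh}
b_1:=\frac12\,\EE\sum_{e\ni o}Q(e,e),\qquad
\bar h:=\EE\sum_{y}C(o,y)\int\log\frac{d\nu_o}{d\nu_y}\,d\nu_o .
\end{equation}

\begin{Assumption}\label{ass}
$(G,o)$ is an ergodic unimodular random network. The conductances of its edges lie in
$[c_0,1/c_0]$ for a constant $c_0>0$, $\EE[\deg o\,\log\deg o]<\infty$, and $b_1>0$.
\end{Assumption}

The condition $b_1>0$ says exactly that $\cF_M$ contains a non-constant function, so without it
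there is no process to study. Examples come from supercritical Galton-Watson trees, percolation
clusters in the non-uniqueness phase \cite{BLS}, hyperbolic unimodular planar maps \cite{AHNR2},
and all finitely generated groups with positive first $\ell^2$-Betti number.
Assumption \ref{ass} is in force in the following three theorems.

\begin{Theorem}\label{dense}
Almost surely, $\cF_M$ is dense in $L^2(M,\nu)$, and $(\cE_M,\cF_M)$ is a Dirichlet form on this
space. Thus the harmonic functions of finite energy generate the Poisson boundary.
\end{Theorem}

We will see that the spectrum is discrete. Let $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$ be the
eigenvalues and $\phi_k$ orthonormal eigenfunctions, and define
\[
p_t(\xi,\eta):=\sum_{k\geq0}e^{-\sigma_kt}\phi_k(\xi)\phi_k(\eta),\qquad
N(s):=\#\{k\geq1:\sigma_k\leq s\}.
\]

\begin{Theorem}\label{heat}
Almost surely,
\[
-\lim_{t\to0}\frac{\log p_t(\xi,\xi)}{\log t}=1\qquad\text{for $\nu$-a.e. }\xi.
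\]
\end{Theorem}

The last theorem involves a deterministic closed subgroup $\Pi$ of $\R$. It is generated by the
logarithmic cross-ratios of the Na\"im kernel; see Definition \ref{periods}.

\begin{Theorem}\label{weyl}
We have $\Pi\neq\{0\}$, and for every positive $a\in\Pi$,
\begin{equation}\label{weylav}
\lim_{s\to\infty}\frac1a\int_s^{e^as}\frac{N(r)}{r}\,\frac{dr}{r}=\frac{2b_1}{\bar h}
\qquad\text{in probability}.
\end{equation}
If $\Pi=\R$, then
\begin{equation}\label{weyltrue}
\lim_{s\to\infty}\frac{N(s)}s=\lim_{t\to0}\,t\int_Mp_t(\xi,\xi)\,d\nu(\xi)=\frac{2b_1}{\bar h}
\qquad\text{in probability}.
\end{equation}
\end{Theorem}

The constant agrees with that of the disc, viewed as the hyperbolic plane: square integrable harmonic
$1$-forms have density $1/(2\pi)$ there, and the diffusion generated by the Laplacian has entropy $1$.
The average in (\ref{weylav}) cannot always be removed, since on a regular tree the eigenvalues found
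in \cite{K} form a geometric progression.

\begin{Corollary}\label{groups}
Let $\Gamma$ be a finitely generated group with $b_1^{(2)}(\Gamma)>0$. Let $\mu$ be a symmetric,
finitely supported probability measure whose support generates $\Gamma$, let $h(\mu)$ be its
asymptotic entropy, and put $C(x,y)=\mu(x^{-1}y)$ for $x\neq y$.\\
(1) For any one non-constant harmonic function $u$ of finite energy, the limits
$\lim_nu(xZ_n)$, $x\in\Gamma$, generate the Poisson boundary.\\
(2) $N(s)/s$ stays between two positive constants for large $s$, and
\[
\sum_{0<\sigma_k\leq s}\frac1{\sigma_k}\sim\frac{2b_1^{(2)}(\Gamma)}{h(\mu)}\log s.
\]
(3) If $\Pi=\R$, then $N(s)\sim2b_1^{(2)}(\Gamma)s/h(\mu)$. This is the case for every $\mu$ when
$\Gamma$ is hyperbolic and not virtually free.
\end{Corollary}

\begin{Corollary}\label{GW}
Take a non-constant offspring distribution with finite mean and $p_0=0$. Let $G$ be the augmented
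Galton-Watson tree, that is, two independent Galton-Watson trees with their roots joined by an edge,
with unit conductances. Then (\ref{weyltrue}) holds with the limit $1/\beta$, where $\beta$ is the
Hausdorff dimension of the harmonic measure.
\end{Corollary}

Theorem \ref{heat} shows that the spectral dimension $2$, obtained in \cite{T} for the simple random
walk on Galton-Watson trees, is universal. The biased walks of \cite{T} do not give unimodular
networks, and we do not treat them. Theorem \ref{dense} is a dichotomy: either all harmonic functions
of finite energy are constant, or they approximate every bounded harmonic function pointwise.
The identifications of the Poisson boundary closest to it rely on a specific geometry, such as
infinitely many ends \cite{W2}, hyperbolicity \cite{A,Ka} or planarity \cite{Ge,AHNR1}.
The passage in the other direction, from functions of finite energy to functions on the Poisson
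boundary, is studied in \cite{ALP,Go}.

Our substitute for Kigami's formula is the observation that the inverse of the generator is a Toeplitz
operator whose symbol is the Green function (Lemma \ref{toeplitz}). We bound the level sets of the
Green function by an inequality between $Q$ and capacity, in the spirit of the isoperimetric
inequality of \cite{LPV}. This produces functions in $\cF_M$ concentrated at the scale $e^{-hn}$,
where $h$ is the entropy per step. They give Theorem \ref{heat} and, by the entropy method of
Kaimanovich and Vershik \cite{KV,Ka}, Theorem \ref{dense}. For Theorem \ref{weyl} we prove a renewal
theorem for the Green function (Proposition \ref{renewal}), which can be seen as a local form of the
equality between Green speed and entropy \cite{BHM}. The use of cross-ratios to find its periods is
adapted from Babillot \cite{Ba}; for hyperbolic groups, see also \cite{INO,GMM}. An alternative
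between arithmetic and non-arithmetic Weyl laws is familiar from self-similar fractals \cite{KL}.

The plan of the paper is the following. Section 2 collects the known facts that we use and gives the
Toeplitz representation. Section 3 is devoted to the Green function. The main theorems and the
corollaries are proved in Section 4.

\section{Preliminaries and known results}
\subsection{Weighted graphs and their Martin boundaries}
All networks are connected, locally finite and without loops. We put $C(x)=\sum_yC(x,y)$, and
$P_x,E_x$ refer to the walk started at $x$ with transition probabilities $C(x,y)/C(x)$.
Each edge $e$ is given an arbitrary orientation $(e^-,e^+)$. For $u:V\to\R$, let
\[
du(e):=\sqrt{C(e)}\,(u(e^+)-u(e^-)),\qquad |\nabla u|^2(x):=\sum_yC(x,y)(u(x)-u(y))^2.
\]
The energy is $\cE(u,v)=\sum_edu(e)dv(e)$, so that $\cE(u):=\cE(u,u)=\frac12\sum_x|\nabla u|^2(x)$.
The space of harmonic functions of finite energy is denoted by $\HD$. Thus $Q$ is the projection
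onto the closed subspace $d(\HD)$, and $Q(e,e')=\langle Q\delta_e,\delta_{e'}\rangle$.
A network with $Q\neq0$ is transient. From now on we consider only transient networks.

The Green function $g(x,y):=\sum_nP_x(Z_n=y)/C(y)$ is symmetric. It satisfies $g(x,y)\leq g(x,x)$,
and $\cE(g(x,\cdot),v)=v(x)$ for finitely supported $v$. For a finite set $A$, let $\tau_A$ and
$\tau_A^+$ be the first times $n\geq0$ and $n\geq1$ at which $Z_n\in A$. Put
$q_A(x):=C(x)P_x(\tau_A^+=\infty)$ for $x\in A$, and $\capa(A):=\sum_{x\in A}q_A(x)$.
Decomposing at the last visit to $A$ gives
\begin{equation}\label{last}
P_z(\tau_A<\infty)=\sum_{x\in A}g(z,x)q_A(x).
\end{equation}
Reversing paths gives, for $x\in A$,
\begin{equation}\label{reverse}
C(x)P_x(Z_n=y,\ \tau_A^+>n)=C(y)P_y(\tau_A=n,\ Z_n=x).
\end{equation}

\begin{Theorem}\cite[Chapter 7]{W}
The kernel $K_x(y,z):=g(y,z)/g(x,z)$ extends continuously to $z\in M$, and the functions
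$K_o(y,\cdot)$, $y\in V$, separate the points of $M$. The walk converges a.s.\ to a point
$Z_\infty\in M$, and every shift-invariant function of the path is a.s.\ a function of $Z_\infty$.
The measures $\nu_x$ are equivalent, and $d\nu_y/d\nu_x=K_x(y,\cdot)$.
\end{Theorem}

\begin{Theorem}\label{royden}\cite{ALP}, \cite[Chapter 9]{LP}
(1) If $\cE(v)<\infty$, there is $u\in\HD$ with $\cE(u)\leq\cE(v)$ and $v(Z_n)-u(Z_n)\to0$ a.s.\\
(2) Define the free and wired resistances by
\[
R^F(x,y):=\sup_{0<\cE(v)<\infty}\frac{(v(x)-v(y))^2}{\cE(v)},\qquad
R^W(x,y):=g(x,x)+g(y,y)-2g(x,y).
\]
Then $R^F\geq R^W$, and $Q(e,e)=C(e)(R^F-R^W)(e^-,e^+)$.
\end{Theorem}

\subsection{The jump process on the boundary of a deterministic network}
For a function $w$ on $V$ and an edge $e$, we write $w(e):=w(e^-)+w(e^+)$. Define
\[
\gamma(e):=g(o,e^-)+g(o,e^+),\qquad n(\lambda):=\#\{e:\gamma(e)\geq\lambda\}.
\]
We regard $\gamma$ as a multiplication operator, and put $T:=Q\gamma Q$.

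\begin{Lemma}\label{toeplitz}
(1) $H$ is a bijection from $\cF_M$ to $\HD$, and for $u=Hf\in\HD$,
\begin{equation}\label{LP}
\int(f-u(o))^2d\nu=\sum_yg(o,y)|\nabla u|^2(y)=\langle T\,du,du\rangle.
\end{equation}
(2) The form $(\cE_M,\cF_M)$ is closed and Markovian. The closure of $\cF_M$ in $L^2(M,\nu)$ is the
$L^2$-space of the $\sigma$-field generated by $\cF_M$.\\
(3) If $n(\lambda)<\infty$ for all $\lambda>0$, the form has discrete spectrum on this closure.
The numbers $1/\sigma_k$, $k\geq1$, are the nonzero eigenvalues of $T$, and $N(s)\leq n(1/s)$.
\end{Lemma}
\begin{proof}
For $u\in\HD$, the sum in (\ref{LP}) is the expected quadratic variation of the martingale $u(Z_n)$,
and it is at most $2g(o,o)\cE(u)$. So $u(Z_n)$ converges a.s.\ and in $L^2$, from any starting point,
to a limit $f(Z_\infty)$ with $Hf=u$. Conversely $Hf(Z_n)\to f(Z_\infty)$ for $f\in L^2(M,\nu)$.
This proves (1).

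By (\ref{LP}), $\cE_M(f,f)+\|f\|_2^2$ is comparable to $\cE(u)+u(o)^2$, so the form is closed.
If $F:\R^k\to\R$ is Lipschitz and $f_1,\dots,f_k\in\cF_M$, apply Theorem \ref{royden} (1) to
$F(Hf_1,\dots,Hf_k)$. It shows that $F(f_1,\dots,f_k)\in\cF_M$, and that normal contractions do not
increase $\cE_M$. This gives (2).

In (3), $\gamma$ is compact. So $T$ is compact, it is injective on $d(\HD)$, and by the min-max
principle it has at most $n(\lambda)$ eigenvalues in $[\lambda,\infty)$. Take an orthonormal
eigenbasis $du_k$ of $d(\HD)$ with $u_k(o)=0$. By (\ref{LP}), the functions $H^{-1}u_k$ and the constant
function diagonalize both $\cE_M$ and the inner product of $L^2(M,\nu)$.
\end{proof}

\subsection{Unimodular random networks}
We follow \cite{AL}. Networks may carry marks, such as the labels of the edges of a Cayley graph.
Functions of a network with distinguished vertices, paths or other data are always measurable and
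invariant under isomorphisms. A random rooted network $(G,o)$ with law $\PP$ is {\it unimodular} if
it satisfies the mass transport principle
\[
\EE\sum_xF(G,o,x)=\EE\sum_xF(G,x,o)\qquad\text{for all }F\geq0.
\]
A property that holds a.s.\ at the root then holds a.s.\ at every vertex. The network is
{\it ergodic} if events that do not depend on the root have probability $0$ or $1$.
In the rest of the paper we work under Assumption \ref{ass}. By ergodicity, $Q\neq0$ a.s.

Bias $\PP$ by $C(o)$, and run two independent walks $\{Z_n\}_{n\geq0}$ and $\{Z_{-n}\}_{n\geq0}$ from
$o$. The law $\hat\PP$ of $(G,\{Z_n\}_{n\in\mathbb Z})$ is invariant and ergodic under the shift
$\theta$ \cite[Section 4]{AL}. Given $(G,o)$, the limits $Z_{-\infty}$ and $Z_\infty$ are independent
with law $\nu$.

A positive superharmonic function $w$, such as $g(z,\cdot)$ or $K_o(\cdot,\xi)$, satisfies
\begin{equation}\label{harnack}
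w(x)\leq c_0^{-2}\deg(y)\,w(y)\qquad\text{for }x\sim y.
\end{equation}
Hence $\sup_\xi|\log K_o(Z_1,\xi)|$ is $\hat\PP$-integrable, and $\bar h<\infty$. Also $\bar h>0$,
because $Q(e,e)>0$ implies $\nu_{e^-}\neq\nu_{e^+}$. Exchanging $o$ and $y$ in (\ref{bh}) by mass
transport, and writing $K=K_o(y,\cdot)$, we get
\begin{equation}\label{hforms}
\bar h=\EE\sum_yC(o,y)\int K\log K\,d\nu=\frac12\,\EE\sum_yC(o,y)\int(K-1)\log K\,d\nu.
\end{equation}
Put $h:=\bar h/\EE[C(o)]$ and $r_n:=-\log K_o(Z_n,Z_{-\infty})$. Both $r_n$ and
$\log K_o(Z_n,Z_\infty)$ are additive cocycles over $\theta$. By (\ref{bh}), (\ref{hforms}) and
Birkhoff's theorem,
\begin{equation}\label{birk}
\lim_{n\to\pm\infty}\frac{r_n}n=\lim_{n\to\infty}\frac1n\log K_o(Z_n,Z_\infty)=h\qquad\hat\PP\text{-a.s.}
\end{equation}

\section{Green functions on unimodular random networks}
\subsection{The size of the level sets}
\begin{Lemma}\label{foster}
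For every finite $A\subset V$, we have $\sum_{e\subset A}Q(e,e)\leq\sum_{x\in A}q_A(x)g(x,x)$.
\end{Lemma}
\begin{proof}
For distinct $x,y\in A$, put $C_A(x,y):=C(x)P_x(\tau_A^+<\infty,\ Z_{\tau_A^+}=y)$. This defines a
connected network on $A$, with $C_A\geq C$. Let $L_A$ be its nonnegative Laplacian matrix and $R_A$
its effective resistance. By watching the walk only while it is in $A$, we see that
\begin{equation}\label{DeltaA}
\Delta_A:=L_A+\operatorname{diag}(q_A)\quad\text{is the inverse of the matrix }(g(x,y))_{x,y\in A}.
\end{equation}
Exhaust $G$ by finite connected induced subnetworks $G_j\supset A$, and define $C_{A,j},L_{A,j}$ in the
same way from the walk on $G_j$. The Dirichlet principle on $G_j$ gives
$\cE(v)\geq\langle L_{A,j}v,v\rangle$. Each finite path has eventually the same weight in $G_j$ as in
$G$, so $\liminf_jC_{A,j}\geq C_A$. Therefore $\cE(v)\geq\langle L_Av,v\rangle$ for all $v$, and
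$R_A\geq R^F\geq R^W$ on $A\times A$. Summing over unordered pairs in $A$, we have
\[
\sum C_AR_A=\#A-1,\qquad
\sum C_AR^W=\Tr(L_A\Delta_A^{-1})=\#A-\sum_{x\in A}q_A(x)g(x,x),
\]
where the first equality is Foster's theorem. By Theorem \ref{royden} (2),
$\sum_{e\subset A}Q(e,e)\leq\sum C_A(R_A-R^W)$, and the claim follows.
\end{proof}

Let $W_m$ be the set of starting points of paths with the following properties: the length is at most
$m$, every vertex $y$ of the path has $\deg y\leq m$ and $g(y,y)\leq m$, and the last edge $e$ has
$Q(e,e)\geq1/m$. Since $Q\neq0$, the sets $W_m$ increase to $V$. Below, $c_m$ denotes a finite
deterministic constant which depends on $m$ and may change from line to line.

\begin{Lemma}\label{hit}
If $A\subset W_m$ and $g(z,\cdot)\geq\lambda>0$ on $A$, then $\lambda\,\#A\leq c_mP_z(\tau_A<\infty)$.
\end{Lemma}
\begin{proof}
We may take $A$ finite. Choose one path as above for each point of $A$, and let $B$ be the set of
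endpoints of their last edges. An edge is the last edge of at most $c_m$ such paths, so
Lemma \ref{foster} gives $\#A\leq c_m\capa(B)$. From each point of $B$, the walk reaches $A$ with
probability at least $1/c_m$. Using (\ref{last}) twice,
\[
\frac{\capa(B)}{c_m}\leq\sum_{y\in B}\sum_{x\in A}q_B(y)g(y,x)q_A(x)\leq\capa(A).
\]
Finally, $\lambda\capa(A)\leq P_z(\tau_A<\infty)$ by (\ref{last}).
\end{proof}

For a function $Y$ of $(G,o)$, put $\|Y\|_{(m)}:=\EE[|Y|\one_{\{o\in W_m\}}]$. We write
$Y_t\Rightarrow Y$ if $\|Y_t-Y\|_{(m)}\to0$ for every $m$. This implies convergence in probability.

\begin{Corollary}\label{level}
For $F\geq0$ and $\lambda>0$,
\begin{equation}\label{star}
\Big\|\sum_xF(G,x)\one_{\{g(o,x)\geq\lambda\}}\Big\|_{(m)}\leq\frac{c_m}\lambda\,\EE[F(G,o)],
\qquad\|n(\lambda)\|_{(m)}\leq\frac{c_m}\lambda.
\end{equation}
Almost surely, $n(\lambda)$ is finite for all $\lambda>0$, and $n(\lambda)\leq\lambda^{-1-o(1)}$
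as $\lambda\to0$.
\end{Corollary}
\begin{proof}
By mass transport, the first norm equals $\EE[F(G,o)\,\#\{z\in W_m:g(z,o)\geq\lambda\}]$, and
Lemma \ref{hit} applies. For the second bound, take $F=\deg$ and replace $\lambda$ by $\lambda/2$.
The last claim follows from the Borel-Cantelli lemma along $\lambda=2^{-j}$.
\end{proof}

In particular, Lemma \ref{toeplitz} (3) applies almost surely. The rest of this section is needed only
for the Weyl law.

\subsection{The Na\"im kernel and its periods}
We construct the kernel of Na\"im \cite{N} from the two ends of a trajectory of random interlacements
\cite{Te}, as is also done in \cite{Sa}. For $A$ finite and $x\in A$, put
\[
\nu_x^A:=C(x)P_x(\tau_A^+=\infty,\ Z_\infty\in\cdot\,),\qquad J_A:=\sum_{x\in A}\nu_x^A\otimes\nu_x.
\]
Let $A\subset B$. Decomposing at the last visit to $B$ and using (\ref{reverse}), we obtain
$\nu_x^A=\sum_{y\in B}P_y(\tau_A<\infty,Z_{\tau_A}=x)\,\nu_y^B$. Hence
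\begin{equation}\label{Jmono}
J_B-J_A=\sum_{y\in B}\nu_y^B\otimes P_y(\tau_A=\infty,\ Z_\infty\in\cdot\,)\geq0.
\end{equation}
Similarly $\nu_x=\sum_{y\in A}g(x,y)\nu_y^A$ for $x\in A$. So by (\ref{DeltaA}), the density of $J_A$
with respect to $\nu_z\otimes\nu_z$ is $\sum_{x,y\in A}\Delta_A(x,y)K_z(y,\xi)K_z(x,\eta)$.
Let $\Theta_z(\xi,\eta)$ be the a.e.\ increasing limit of these densities as $A\uparrow V$.
It is symmetric, it is at least $1/g(z,z)$ (take $A=\{z\}$), and
\begin{equation}\label{naim}
\Theta_x(\xi,\eta)=\frac{\Theta_o(\xi,\eta)}{K_o(x,\xi)K_o(x,\eta)}.
\end{equation}

\begin{Lemma}
Almost surely, $\Theta_o$ is finite $\nu\otimes\nu$-a.e.
\end{Lemma}
\begin{proof}
Take a non-constant $u=Hf\in\HD$. By (\ref{LP}) with root $x$, and (\ref{last}),
\[
\sum_{x\in A}q_A(x)\int(f-u(x))^2d\nu_x=\sum_yP_y(\tau_A<\infty)|\nabla u|^2(y)\leq2\cE(u).
\]
Stopping the martingale $u(Z_n)$ at $\tau_A^+$ and using (\ref{reverse}), we also get
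\[
\sum_{x\in A}\int(f-u(x))^2d\nu_x^A\leq\sum_{x\in A}C(x)E_x\sum_{n<\tau_A^+}
\frac{|\nabla u|^2(Z_n)}{C(Z_n)}=\sum_yP_y(\tau_A<\infty)|\nabla u|^2(y).
\]
Thus $\int(f(\xi)-f(\eta))^2dJ_A\leq8\cE(u)$ for all $A$, and $\Theta_o$ is finite a.e.\ on the
non-null set $\{f(\xi)\neq f(\eta)\}$. The event $\{\Theta_o(Z_{-\infty},Z_\infty)<\infty\}$ is
shift-invariant by (\ref{naim}), so it has full probability.
\end{proof}

\begin{Definition}\label{periods}
Sample $(G,o)$, and then independent points $\xi,\xi',\eta,\eta'$ with law $\nu$. Let $\Pi$ be the
closed subgroup of $\R$ generated by the support of the law of
\[
\mathcal R:=\log\frac{\Theta_o(\xi,\eta)\,\Theta_o(\xi',\eta')}{\Theta_o(\xi',\eta)\,\Theta_o(\xi,\eta')}.
\]
\end{Definition}

Define a measure $\mathfrak m_G$ on $(0,\infty)^V$, and a measure $\bm$ on triples $(G,o,w)$, by
\[
\int\Phi\,d\mathfrak m_G:=\int_M\int_0^\infty\Phi(sK_o(\cdot,\xi))\,\frac{ds}{s^2}\,d\nu(\xi),\qquad
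\bm(\Phi):=\EE\int\Phi(G,o,w)\,d\mathfrak m_G(w).
\]
A change of the variable $s$ shows that $\mathfrak m_G$ does not depend on the root, and that its image
under $w\mapsto e^vw$ is $e^v\mathfrak m_G$. Note also that $\mathfrak m_G(w(o)\geq\lambda)=1/\lambda$.

\begin{Proposition}\label{hopf}
(1) $\Pi\neq\{0\}$.\\
(2) Let $\rho$ be bounded, and suppose that $\bm$-a.e.\ $\rho(G,o,w)=\rho(G,y,w)$ for all $y\sim o$.
Then $\rho(G,o,e^aw)=\rho(G,o,w)$ $\bm$-a.e.\ for each $a\in\Pi$. If this holds for each $a\in\R$,
then $\rho$ is a.e.\ constant.
\end{Proposition}
\begin{proof}
Write $\xi=Z_{-\infty}$ and $\eta=Z_\infty$.

(1) Suppose $\mathcal R=0$ a.s. By Fubini's theorem and symmetry,
$\Theta_x=\vartheta_x\otimes\vartheta_x$ for an a.e.\ unique positive function $\vartheta_x$.
By (\ref{naim}), $r_n=\log\vartheta_{Z_n}(\xi)-\log\vartheta_o(\xi)$. This sequence is tight by
stationarity, which contradicts (\ref{birk}).

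(2) It suffices to treat $\int\kappa(v)\rho(G,o,e^{-v}w)dv$ for smooth compactly supported $\kappa$.
So we may assume that
\[
\psi(v):=\rho(G,o,e^vK_o(\cdot,\xi))
\]
is bounded and Lipschitz in $v$, with deterministic constants. The hypothesis on $\rho$ gives
\begin{equation}\label{psi}
\psi(v)\circ\theta^n=\psi(v+r_n).
\end{equation}
If $\psi$ does not depend on $v$, it is therefore a.s.\ constant by ergodicity. This is the last claim.

Let $\omega$ be the two-sided path. Let $\omega'$ have the same network and the same future, but an
independent past, and mark by a prime the quantities attached to $\omega'$. For every real measurable
function $Y$,
\begin{equation}\label{forget}
Y(\theta^n\omega)-Y(\theta^n\omega')\to0\quad\text{in probability as }n\to\infty.
\end{equation}
Indeed, both arguments have law $\hat\PP$, and $Y$ is a limit in probability of functions of
$(G,\{Z_k\}_{k\geq-j})$, for which the difference vanishes when $n\geq j$.

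Apply (\ref{forget}) to $Y=\log\Theta_o(\xi,\eta)$. By (\ref{naim}), we find that
\[
r'_n-r_n\to\delta:=\log\Theta_o(\xi,\eta)-\log\Theta_o(\xi',\eta)\quad\text{in probability}.
\]
Put $D(v):=|\psi(v)-\psi'(v+\delta)|$. Applying (\ref{forget}) to $Y=\psi(v)$ and using (\ref{psi}), we
get $D(r_n+v)\to0$ in probability for each $v$. Since $D$ is bounded and the increments
$r_{n+1}-r_n$ are identically distributed and integrable, $\int_{r_n}^{r_{n+1}}D\to0$ in $L^1$.
Summing over $n$ and using (\ref{birk}), we obtain $t^{-1}\int_0^tD\to0$ in probability as
$t\to\infty$. This statement involves only $(G,o,\xi,\xi',\eta)$, so it also holds with an independent
copy $\eta'$ in place of $\eta$. Combining the two,
\begin{equation}\label{besic}
\frac1t\int_0^t|\psi(v)-\psi(v+\mathcal R)|\,dv\to0\quad\text{in probability}.
\end{equation}

For fixed $a$, put $D_a(v):=|\psi(v)-\psi(v+a)|$. By (\ref{psi}), $\int_0^{r_n}D_a$ is an integrable
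additive cocycle. Hence $t^{-1}\int_0^tD_a$ converges a.s.\ to a constant $d(a)$. Since $\psi$ is
Lipschitz, this holds a.s.\ for all $a$ at once, and $d$ is continuous. It is also even and
subadditive, so its zeros form a closed group. By (\ref{besic}), this group contains $\Pi$.

Finally, suppose $d(a)=0$, and fix $j\in\mathbb Z$. The sequence
\[
Y_n:=\frac{1}{\#\{k\in\mathbb Z:|r_k-r_n|\leq1\}}\int_{r_n+j}^{r_n+j+1}D_a(v)\,dv
\]
is stationary, and the denominators are finite by (\ref{birk}). In $Y_1+\dots+Y_n$, each value $D_a(v)$
has total weight at most $1$, and only $v\in[-O(1),hn+o(n)]$ occur. So $\hat\EE[Y_0]\leq h\,d(a)=0$.
As $j$ is arbitrary, $\psi$ has period $a$ almost surely.
\end{proof}

\subsection{The asymptotics of the Green function at infinity}
We call $\Phi(G,x,w)$ a {\it test function} if it is continuous in $w\in(0,\infty)^V$ for the product
topology, and $|\Phi(G,x,w)|\leq F(G,x)\one_{\{w(x)\geq\varepsilon\}}$ for some $\varepsilon>0$ and
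some $F$ with $\EE[F(G,o)]<\infty$. No continuity in $G$ is required. Define
\[
S_t(\Phi):=e^{-t}\sum_{x\in V}\Phi(G,x,e^tg(o,\cdot)).
\]

\begin{Proposition}\label{renewal}
For every test function $\Phi$ and every positive $a\in\Pi$,
\[
\frac1a\int_t^{t+a}S_v(\Phi)\,dv\Rightarrow\frac{\bm(\Phi)}{\bar h}\qquad\text{as }t\to\infty.
\]
\end{Proposition}
\begin{proof}
Call a test function {\it basic} if it is bounded and vanishes unless $w(x)$ lies in a fixed compact
subset of $(0,\infty)$. By (\ref{star}), both $\|S_t(\Phi)\|_{(m)}$ and $\bm(|\Phi|)$ are at most
$c_m\EE[F]/\varepsilon$. Cutting off large values of $F$ and of $w(x)$, we may thus assume that $\Phi$
is basic.

Fix $m$, a sequence $t_j\to\infty$, functions $0\leq\zeta_j(G,o)\leq\one_{\{o\in W_m\}}$ and a
non-principal ultrafilter $\mathcal U$ on $\mathbb N$. For a bounded, compactly supported probability
density $\kappa$ on $\R$ and a basic $\Phi$, set
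\[
\Lambda_\kappa(\Phi):=\lim_{\mathcal U}\EE\Big[\zeta_j\int\kappa(v)S_{t_j+v}(\Phi)\,dv\Big].
\]
Let $\kappa_a:=a^{-1}\one_{[0,a]}$. It is enough to show that, for all these choices,
\begin{equation}\label{goal}
\Lambda_{\kappa_a}(\Phi)=\frac{\bm(\Phi)}{\bar h}\,\lim_{\mathcal U}\EE[\zeta_j].
\end{equation}
Indeed, we can take for $\zeta_j$ the indicator of the event that $o\in W_m$ and the error at time
$t_j$ has a given sign.

{\bf Step 1. $\Lambda_\kappa$ has a bounded density.}
Let $\kappa$ be supported in $[-R,R]$. Suppose first that $\Phi\geq0$ vanishes unless $w(x)\in[b,4b]$.
By mass transport,
\[
\EE[\zeta_jS_t(\Phi)]=\EE\Big[e^{-t}\sum_z\zeta_j(G,z)\,\Phi(G,o,e^tg(z,\cdot))\Big].
\]
Put $\lambda_j:=be^{-t_j-R}$ and $A_j:=\{z\in W_m:\lambda_j\leq g(z,o)\leq4e^{2R}\lambda_j\}$. Only
$z\in A_j$ contribute when $|t-t_j|\leq R$. The function
$\bar\Phi(w):=\int_0^\infty\Phi(G,o,sw)s^{-2}ds$ is bounded and continuous on $\{w(o)=1\}$.
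The substitution $s=e^{t_j+v}g(z,o)$ gives
\[
\EE\Big[\zeta_j\int\kappa(v)S_{t_j+v}(\Phi)\,dv\Big]\leq
4e^{2R}\|\kappa\|_\infty\,\EE\Big[\lambda_j\sum_{z\in A_j}\bar\Phi(K_o(\cdot,z))\Big].
\]
Apply Lemma \ref{hit} to $\{z\in A_j:\bar\Phi(K_o(\cdot,z))>y\}$ and integrate over $y>0$. We get
\[
\lambda_j\sum_{z\in A_j}\bar\Phi(K_o(\cdot,z))\leq
c_mE_o\Big[\sup_{n\geq0}\one_{\{Z_n\in A_j\}}\bar\Phi(K_o(\cdot,Z_n))\Big].
\]
The hitting time of $A_j$ tends to infinity with $j$, and $K_o(\cdot,Z_n)\to K_o(\cdot,Z_\infty)$.
So the right side is bounded, and its upper limit is at most $c_m\int\Phi\,d\mathfrak m_G$.
The constants do not depend on $b$. By a partition of unity in $w(x)$, there is therefore a constant
$c$ with $|\Lambda_\kappa(\Phi)|\leq c\,\bm(|\Phi|)$ for all basic $\Phi$.
Basic functions are dense in $L^1(\bm)$, since they include the bounded continuous functions on the
Polish space of marked rooted networks that satisfy the support condition.
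Hence $\Lambda_\kappa(\Phi)=\bm(\rho_\kappa\Phi)$ for a unique $\rho_\kappa\in L^\infty(\bm)$.

{\bf Step 2. $\rho_\kappa$ does not depend on the root.}
Let $\Psi(G,x,y,w)$ be bounded and continuous. Suppose it vanishes unless $x\sim y$, both degrees are
at most $L$, and $w(x),w(y)\in[1/L,L]$. The basic functions $\sum_y\Psi(G,x,y,w)$ and
$\sum_y\Psi(G,y,x,w)$ have the same sums $S_t$, hence the same $\Lambda_\kappa$. By mass transport,
\[
\EE\sum_{y\sim o}\int\Psi(G,o,y,w)\big(\rho_\kappa(G,o,w)-\rho_\kappa(G,y,w)\big)\,d\mathfrak m_G(w)=0.
\]
Since $\Psi$ is arbitrary, $\rho_\kappa$ satisfies the hypothesis of Proposition \ref{hopf} (2).

{\bf Step 3. $\rho_{\kappa_a}$ is constant.}
We have $S_{t+v}(\Phi)=S_t(\Phi^v)$, where $\Phi^v(G,x,w):=e^{-v}\Phi(G,x,e^vw)$.
Write $\kappa*\rho:=\int\kappa(v)\rho(G,o,e^{-v}w)dv$. The scaling property of $\mathfrak m_G$ then gives
\[
\kappa*\rho_{\kappa_a}=\rho_{\kappa*\kappa_a}=\kappa_a*\rho_\kappa .
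\]
By Proposition \ref{hopf}, $\rho_\kappa$ has period $a$. So the right side is invariant under all
dilations of $w$, and it is constant by the same proposition. Letting $\kappa$ tend to the point mass
at $0$, we see that $\rho_{\kappa_a}$ equals a constant $\rho$.

{\bf Step 4. The value of the constant.}
We use the fact that a unit current crosses each level of the Green function. Let $\chi$ be continuous
and nondecreasing, with $\chi=0$ on $(0,1/2]$ and $\chi=1$ on $[1,\infty)$. For $L\leq\infty$, put
\[
\Phi_L(G,x,w):=\frac12\sum_yC(x,y)\big(w(x)-w(y)\big)\big(\chi(w(x))-\chi(w(y))\big)
\one_{\{\deg x\vee\deg y\leq L\}}.
\]
The function $\chi(e^tg(o,\cdot))$ has finite support by Corollary \ref{level}. Hence
\[
S_t(\Phi_\infty)=\cE\big(g(o,\cdot),\chi(e^tg(o,\cdot))\big)=\chi(e^tg(o,o))\Rightarrow1.
\]
Both $S_t$ and $\bm$ involve only superharmonic $w$. For $L<\infty$, (\ref{harnack}) shows that
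$\Phi_L$ agrees on such $w$ with a basic function. It also shows that an edge $\{x,y\}$ with
$w(x)\geq w(y)$ contributes to $\sum_z\Phi_\infty(G,z,w)$ at most
\[
c_0^{-1}w(x)\one_{\{1/2\leq w(x)\leq c_0^{-2}\deg y\}}\leq
c_0^{-1}\sum_{i\geq-1}2^{i+1}\one_{\{w(x)\geq2^i\}}\one_{\{2^i\leq c_0^{-2}\deg y\}}.
\]
Applying (\ref{star}) for each $i$, we obtain
\[
\sup_t\|S_t(\Phi_\infty-\Phi_L)\|_{(m)}\leq
c_m\EE\sum_{y\sim o}(1+\log\deg y)\one_{\{\deg o\vee\deg y>L\}}.
\]
This tends to $0$ as $L\to\infty$, because $\EE\sum_{y\sim o}\log\deg y=\EE[\deg o\,\log\deg o]<\infty$.
By monotone convergence, $\lim_{\mathcal U}\EE[\zeta_j]=\lim_L\rho\,\bm(\Phi_L)=\rho\,\bm(\Phi_\infty)$.
Finally, for $K>0$,
\[
\int_0^\infty(s-sK)\big(\chi(s)-\chi(sK)\big)\frac{ds}{s^2}=(K-1)\log K,
\]
so $\bm(\Phi_\infty)=\bar h$ by (\ref{hforms}). This proves (\ref{goal}).
\end{proof}

\begin{Corollary}\label{edges}
Let $\Psi(G,e,w)$ be a bounded function of an unoriented edge, continuous in $w$, and equal to $0$ when
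$w(e)$ is less than some fixed $\varepsilon>0$. Then for positive $a\in\Pi$,
\[
\frac1a\int_t^{t+a}e^{-v}\sum_e\Psi(G,e,e^vg(o,\cdot))\,dv\Rightarrow
\frac1{2\bar h}\,\EE\sum_{e\ni o}\int\Psi(G,e,w)\,d\mathfrak m_G(w).
\]
\end{Corollary}
\begin{proof}
Take a continuous $\alpha:[0,1]\to[0,1]$ with $\alpha(r)+\alpha(1-r)=1$ and $\alpha=0$ on $[0,1/3]$.
Apply Proposition \ref{renewal} to $\Phi(G,x,w)=\sum_{e\ni x}\alpha(w(x)/w(e))\Psi(G,e,w)$, and compute
$\bm(\Phi)$ by mass transport.
\end{proof}

\section{Proof of the main theorems}
We begin by constructing well localized functions in $\cF_M$. Let $Q'$ be a nonzero orthogonal
projection with $Q'\leq Q$, which depends measurably and equivariantly on the unrooted network.
The theorems need only $Q'=Q$; the general case serves for Corollary \ref{groups} (1).
For an edge $e$, let $f_e\in\cF_M$ be determined by $d(Hf_e)=Q'\delta_e$ and $\int f_e\,d\nu=0$.
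By (\ref{LP}),
\begin{equation}\label{fe}
\cE_M(f_e,f_e)=Q'(e,e)\leq1,\qquad\|f_e\|_2^2=\sum_{e'}\gamma(e')Q'(e,e')^2.
\end{equation}
We write $f_n$ for $f_e$ with $e=\{Z_{n-1},Z_n\}$.

\begin{Proposition}\label{local}
There is a constant $c>0$ such that the following hold $\hat\PP$-a.s.\\
(1) For each $\varepsilon\in(0,h)$, we have $\|f_n\|_2^2\leq2e^{-(h-\varepsilon)n}$ for all large $n$.\\
(2) $|f_n(Z_\infty)|\geq c$ for all $n$ in a set $I\subset\mathbb N$ that has a positive asymptotic density.
\end{Proposition}
\begin{proof}
(1) Put $\lambda_n:=e^{-(h-\varepsilon)n}$. If $\|f_e\|_2^2>2\lambda_n$, then (\ref{fe}) gives
\[
\sum_{e':\gamma(e')\geq\lambda_n}\gamma(e')Q'(e,e')^2>\lambda_n.
\]
The sum of the left side over all $e$ is at most $\sum_{e':\gamma(e')\geq\lambda_n}\gamma(e')$. This is
$e^{o(n)}$, by Corollary \ref{level} and a dyadic decomposition. So the set $B_n$ of endpoints of edges
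with $\|f_e\|_2^2>2\lambda_n$ has at most $e^{(h-\varepsilon/2)n}$ elements for large $n$.

Let $\pi_n(x):=P_o(Z_n=x)$. Since $\sum_x\pi_n(x)K_o(x,\cdot)=1$ a.e., (\ref{birk}) shows that
eventually $\pi_n(Z_n)\leq1/K_o(Z_n,Z_\infty)\leq e^{-(h-\varepsilon/4)n}$. On the other hand, for
large $n$,
\[
P_o\big(Z_n\in B_n,\ \pi_n(Z_n)\leq e^{-(h-\varepsilon/4)n}\big)\leq e^{-\varepsilon n/4}.
\]
By the Borel-Cantelli lemma, $Z_n\notin B_n$ eventually.

(2) The variable $Y_n:=|f_n(Z_\infty)-f_n(Z_{-\infty})|$ does not change if we add a constant to $f_n$
or change its sign. So $Y_n$ is a stationary ergodic sequence. With positive probability $f_1$ is not
constant. Given $(G,Z_0,Z_1)$, the law of $(Z_{-\infty},Z_\infty)$ is equivalent to $\nu\otimes\nu$.
Hence $\hat\PP(Y_1\geq2c)>0$ for some $c>0$, and $\{n:Y_n\geq2c\}$ has a positive density.
Given the network and the future, $Z_{-\infty}$ has law $\nu$, and $\sum_n\|f_n\|_2^2<\infty$ by (1).
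Thus $f_n(Z_{-\infty})\to0$ a.s., and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $\cD$ be the $\sigma$-field on $M$ generated by the functions $f_e$. It does not depend on the root.
By Lemma \ref{toeplitz} (2), it suffices to show that $\cD$ is the Borel $\sigma$-field up to null sets.

Let $K_x^{\cD}(y,\cdot)$ be the derivative of $\nu_y|_{\cD}$ with respect to $\nu_x|_{\cD}$. It is the
conditional expectation of $K_x(y,\cdot)$ given $\cD$ under $\nu_x$. As in (\ref{birk}),
$n^{-1}\log K_o^{\cD}(Z_n,Z_\infty)$ converges a.s.\ to
\[
h_{\cD}:=\frac1{\EE[C(o)]}\,\EE\sum_yC(o,y)\int K_o^{\cD}(y,\cdot)\log K_o^{\cD}(y,\cdot)\,d\nu.
\]
The set $U_n:=\{|f_n|\geq c\}$ belongs to $\cD$, and $\nu(U_n)\leq\|f_n\|_2^2/c^2$.
Given $Z_0,\dots,Z_n$, the point $Z_\infty$ has law $\nu_{Z_n}$. Therefore
\[
P_o\big(Z_\infty\in U_n,\ K_o^{\cD}(Z_n,Z_\infty)\leq e^{(h-2\varepsilon)n},\
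\|f_n\|_2^2\leq2e^{-(h-\varepsilon)n}\big)\leq2c^{-2}e^{-\varepsilon n}.
\]
By the Borel-Cantelli lemma and Proposition \ref{local}, we have
$K_o^{\cD}(Z_n,Z_\infty)>e^{(h-2\varepsilon)n}$ for all large $n\in I$. Hence $h_{\cD}\geq h$.

Compare this with (\ref{hforms}). Since $r\log r$ is strictly convex, Jensen's inequality forces
$K_o^{\cD}(y,\cdot)=K_o(y,\cdot)$ a.e.\ for all $y\sim o$. The same then holds across every edge, so
every $K_o(y,\cdot)$, $y\in V$, is $\cD$-measurable up to null sets. These functions generate the
Borel $\sigma$-field of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
{\bf Upper bound.} By Lemma \ref{toeplitz} (3) and Corollary \ref{level}, $N(s)\leq s^{1+o(1)}$.
So $\int p_t(\xi,\xi)d\nu=\sum_ke^{-\sigma_kt}\leq t^{-1-o(1)}$. Apply Markov's inequality and the
Borel-Cantelli lemma along $t=2^{-j}$. Since $p_t(\xi,\xi)$ is nonincreasing in $t$, we get
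$p_t(\xi,\xi)\leq t^{-1-o(1)}$ for $\nu$-a.e.\ $\xi$.

{\bf Lower bound.} Write $p_tf$ for the semigroup applied to $f$, and put $t_n:=e^{-(h+2\varepsilon)n}$.
From $(1-e^{-r})^2\leq r$ and (\ref{fe}), we get $\|p_tf_e-f_e\|_2^2\leq t$. Conditioning on
$Z_0,\dots,Z_n$ as above,
\[
P_o\big(|p_{t_n}f_n-f_n|(Z_\infty)\geq c/2,\ K_o(Z_n,Z_\infty)\leq e^{(h+\varepsilon)n}\big)
\leq4c^{-2}e^{-\varepsilon n}.
\]
By (\ref{birk}) and Proposition \ref{local}, $|p_{t_n}f_n(Z_\infty)|\geq c/2$ for all large $n\in I$.
The Cauchy-Schwarz inequality in the eigenfunction expansion gives
$|p_tf(\xi)|^2\leq\|f\|_2^2\,p_{2t}(\xi,\xi)$ for a.e.\ $\xi$. Hence
\[
p_{2t_n}(Z_\infty,Z_\infty)\geq\frac{c^2}8e^{(h-\varepsilon)n}\qquad\text{for all large }n\in I.
\]
The ratio of consecutive elements of $I$ tends to $1$. By monotonicity in $t$,
\[
\liminf_{t\to0}\frac{\log p_t(Z_\infty,Z_\infty)}{\log(1/t)}\geq\frac{h-\varepsilon}{h+2\varepsilon}.
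\]
Since $Z_\infty$ has law $\nu$, letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
The first claim is Proposition \ref{hopf} (1). Fix a positive $a\in\Pi$. For a function $F$ that
vanishes near $0$, put
\[
I_t(F):=\frac1a\int_t^{t+a}e^{-v}\Tr F(e^vT)\,dv,\qquad I_t:=I_t(\one_{[1,\infty)}).
\]
By Lemma \ref{toeplitz}, $I_{\log s}$ is the average in (\ref{weylav}).

{\bf Existence of the limit.} Let $F$ be bounded, nondecreasing and Lipschitz, with $F=0$ on
$[0,\delta]$. For $L\geq2/\delta$, put $\chi_L(r):=(r-1/L)_+\wedge L$. Given $w$, let $D_w$ be the
multiplication by $\chi_L(w(e))^{1/2}$, and set
\[
\Psi(G,e,w):=\langle F(D_wQD_w)\delta_e,\delta_e\rangle.
\]
This function is bounded, and it vanishes if $w(e)\leq1/L$. The operators $D_w$ are uniformly bounded
and strongly continuous in $w$, so $\Psi$ is continuous in $w$. For $w=sg(o,\cdot)$, the operator
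$D_wQD_w$ has the same nonzero eigenvalues as $T_{s,L}:=Q\chi_L(s\gamma)Q$. So by Corollary \ref{edges},
\[
\frac1a\int_t^{t+a}e^{-v}\Tr F(T_{e^v,L})\,dv\Rightarrow\ell_L
\]
for a constant $\ell_L$. Now $0\leq sT-T_{s,L}\leq1/L+B$, where $B$ has rank at most $n(L/s)$.
Also $T_{s,L}$ has at most $n(\delta/(2s))$ eigenvalues in $[\delta/2,\infty)$. By the min-max principle,
\[
0\leq\Tr F(sT)-\Tr F(T_{s,L})\leq\|F\|_\infty\,n(L/s)+\frac{\operatorname{Lip}(F)}L\,n(\delta/(2s)).
\]
By (\ref{star}), the right side has $\|\cdot\|_{(m)}$-norm $O(s/L)$, uniformly in $s$.
Hence $\ell_L$ converges to some $\ell(F)$, and $I_t(F)\Rightarrow\ell(F)$.

Shifting $t$ shows that $\ell(F(e^\varepsilon\,\cdot))=e^\varepsilon\ell(F)$. For each $\varepsilon>0$ we
can choose $F$ with $F\leq\one_{[1,\infty)}\leq F(e^\varepsilon\,\cdot)$, and the corresponding numbers
$\ell(F)$ are bounded by (\ref{star}). It follows that $I_t\Rightarrow\ell$ for some constant $\ell$.

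{\bf Value of the limit.} We claim that for $\lambda>0$,
\begin{equation}\label{berezin}
0\leq\sum_e(\gamma(e)-\lambda)_+Q(e,e)-\Tr(T-\lambda)_+\leq\lambda\,n(\lambda).
\end{equation}
The first inequality, which is of Berezin's type, follows from $T-\lambda\leq Q(\gamma-\lambda)_+Q$.
For the second, note that $T\geq T':=Q\gamma\one_{\{\gamma\geq\lambda\}}Q$ and that $T'$ has rank at
most $n(\lambda)$. So $\Tr(T-\lambda)_+\geq\Tr T'-\lambda n(\lambda)$, which proves the claim.

For $R>1$, let $F_R(r):=(r-1)_+-(r-R)_+=\int_1^R\one_{[y,\infty)}(r)\,dy$. On the one hand,
\[
I_t(F_R)=\int_1^RI_{t-\log y}\,\frac{dy}y\Rightarrow\ell\log R.
\]
On the other hand, (\ref{berezin}) with $\lambda=1/s$ and $\lambda=R/s$, together with (\ref{star}), gives
\[
\frac1s\Big\|\Tr F_R(sT)-\sum_eF_R(s\gamma(e))Q(e,e)\Big\|_{(m)}\leq c_m,
\]
with $c_m$ independent of $s$ and $R$. For $e=\{o,y\}$, we have
\[
\int F_R(w(e))\,d\mathfrak m_G(w)=\int(1+K_o(y,\xi))\,d\nu(\xi)\int_0^\infty F_R(r)\frac{dr}{r^2}=2\log R.
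\]
So Corollary \ref{edges}, applied to $F_R(w(e))Q(e,e)$, gives the limit $(2b_1/\bar h)\log R$. Therefore
\[
\PP(o\in W_m)\,\big|\ell-2b_1/\bar h\big|\log R\leq c_m.
\]
Taking $m$ large and letting $R\to\infty$, we obtain $\ell=2b_1/\bar h$. This proves (\ref{weylav}).

If $\Pi=\R$, then $a$ can be arbitrarily small. Since
$e^{-a}I_{t-a}\leq e^{-t}N(e^t)\leq e^aI_t$, we get $N(s)/s\Rightarrow\ell$. Finally,
\[
t\int p_t(\xi,\xi)\,d\nu(\xi)=t+\int_0^\infty tN(r/t)\,e^{-r}dr\Rightarrow\ell\qquad\text{as }t\to0
\]
by dominated convergence, because $\|tN(r/t)\|_{(m)}\leq c_mr$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
The labelled Cayley graph is a deterministic unimodular network. For it, $b_1=b_1^{(2)}(\Gamma)$
\cite[Section 10.8]{LP} and $\bar h=h(\mu)$ \cite{KV}.

For (1), let $Q'$ be the projection onto the closed span of the gradients of the translates of $u$.
By (\ref{LP}), each $f_e$ is an $L^2$-limit of linear combinations of constants and of the boundary
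values of these translates. The proof of Theorem \ref{dense} shows that the $f_e$ generate the Poisson
boundary.

Claim (2) follows from (\ref{weylav}), the monotonicity of $N$, and the identity
$\sum_{0<\sigma_k\leq s}1/\sigma_k=N(s)/s+\int_0^sN(r)r^{-2}dr$.

For (3), it remains to check that $\Pi=\R$ in the hyperbolic case. Then $M$ is the Gromov boundary
\cite{A}, and $\nu$ has full support. The ratio $g(x,y)/(g(o,x)g(o,y))$ extends to a continuous function
$\Theta':M\times M\to(0,\infty]$, which is infinite exactly on the diagonal \cite{NS}.
It obeys the rule (\ref{naim}) under a change of root, so $\Theta_o/\Theta'$ is a.e.\ constant by
ergodicity. If $\Gamma$ is not virtually free, $M$ has a connected subset containing two distinct points
$\xi,\xi'$. The continuous function $\eta\mapsto\log(\Theta'(\xi,\eta)/\Theta'(\xi',\eta))$ equals
$+\infty$ at $\xi$ and $-\infty$ at $\xi'$, so it takes every real value. Thus the law of $\mathcal R$
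has full support.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GW}]
By \cite{LPP}, the augmented tree is the degree-biased version of an ergodic unimodular tree, and the
walk has speed $v=\sum_kp_k(k-1)/(k+1)>0$. In terms of the unimodular law, $v=1-2/\EE[\deg o]$.
On a tree we have $R^F=1$ on edges, and $\EE\sum_{y\sim o}R^W(o,y)=2$, as this is the expected degree of
the wired spanning forest \cite[Section 7]{AL}. So $2b_1=\EE[\deg o]-2>0$,
Assumption \ref{ass} holds, and $2b_1/\bar h=v/h$.

Put $F(x,y):=P_x(\tau_{\{y\}}<\infty)$. If $x$ lies on the ray from $o$ to $\eta$, then
$K_o(x,\eta)=1/F(o,x)$, and the set $\Sigma(x)$ of rays through $x$ has measure
$\nu(\Sigma(x))=F(o,x)\nu_x(\Sigma(x))$. By ergodicity, there are infinitely many $n$ such that $Z_n$
lies on the line from $Z_{-\infty}$ to $Z_\infty$, and the branch at $Z_n$ that contains $Z_\infty$ has
$\nu_{Z_n}$-measure at least a fixed positive constant. For these $n$, (\ref{birk}) gives
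$\nu(\Sigma(Z_n))=e^{-hn+o(n)}$, while $Z_n$ has height $vn+o(n)$. Since $\nu$ has local dimension
$\beta$ almost everywhere \cite{LPP}, we get $\beta=h/v$.

It remains to show that $\Pi=\R$. By (\ref{Jmono}) with $A=\{x\}$, we have
$\Theta_x(\xi,\eta)=1/g(x,x)$ whenever $x$ separates $\xi$ from $\eta$. Let $o$ and $o'$ be the roots
of the two Galton-Watson trees, and let $X$ and $X'$ be the effective conductances of these trees.
With positive probability, $\xi,\eta$ lie in different branches of the first tree and $\xi',\eta'$
lie in different branches of the second. On this event, (\ref{naim}) gives
\[
e^{\mathcal R}=\frac1{F(o,o')F(o',o)}=(1+X)(1+X').
\]
A proper closed subgroup of $\R$ is countable, so it suffices to show that $X$ has no atoms.

If the root has $k$ children, then $X=B_1+\dots+B_k$, where the $B_i$ are independent copies of
$X/(1+X)>0$. Suppose that $X$ has an atom $r$ of maximal mass $q$. No sum $B_1+\dots+B_k$ has an atom of
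larger mass, so each of them with $p_k>0$ has mass exactly $q$ at $r$. Take such a $k\geq2$.
Then $r-B_2-\dots-B_k$ lies a.s.\ in the finite set of atoms of $B_1$ of mass $q$. So $B_1$, and
hence $X$, takes a finite number $j$ of values. But $B_1+\dots+B_k$ takes at least $k(j-1)+1$ values,
which forces $j=1$. The number of children is then constant, a contradiction.
\end{proof}

\end{document}
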